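# Hyperkähler Manifolds with Involution and Analytic Torsion

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Let $S$ be a $K3$ surface with an anti-symplectic involution whose invariant lattice $M$ has rank $r$. In [Yo1], Yoshikawa formed a number $\tau_M$ from the analytic torsions of the quotient and of the fixed curve. His main theorem states that, for $r\le17$, $\tau_M$ does not depend on the Ricci-flat metric, and that $\tau_M^{-4}$ is the Petersson norm of an automorphic form of weight $(r-6,4)$ on the period domain $\Omega_M$. The divisor of this form is the discriminant locus $\mathcal D_M$. The bound on $r$ was removed in [Yo2], and Ma-Yoshikawa ([M-Y]) expressed the form by Borcherds products and theta constants. Imaike ([I]) constructed an analogous invariant for fourfolds of $K3^{[2]}$-type, and identified it with the norm of an automorphic form in some cases where it reduces to $\tau_M$.

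In this paper we prove the invariance and the automorphy for hyperkähler (that is, irreducible holomorphic symplectic) manifolds of every dimension and deformation type. We also give a formula for the divisor. It leads to an infinite series of Borcherds products on the period domain of Enriques surfaces.

Let a finite group $G$ act holomorphically and isometrically on a compact Kähler manifold $Y$, possibly disconnected. Let $\square^G_{p,q}$ be the Laplacian on invariant $(p,q)$-forms, and let $V_k$ be the $L^2$-covolume of the invariant lattice in $H^k(Y,\mathbb R)^G$. Put

$$T(Y/G):=\prod_{p,q}(\det\square^G_{p,q})^{(-1)^{p+q}pq}\prod_kV_k^{(-1)^kk},\qquad \lambda(Y/G):=\bigotimes_{p>q}\bigl(\det H^{p,q}(Y)^G\bigr)^{(-1)^{p+q}(q-p)}.$$

We omit $G$ when it is trivial. For a curve, $\lambda(Y)=\det H^{1,0}(Y)$.

Let $X$ be a hyperkähler manifold of dimension $2n$, let $\iota$ be an anti-symplectic involution, and put $F=X^\iota$. Using an invariant Ricci-flat Kähler metric, define

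$$\tau(X,\iota):=\mathrm{vol}(X)^{\chi(F)/4}\,T(X/\iota)^2\,T(X)^{-1}\,T(F)^2.\tag{1.1}$$

The polarized deformations of $(X,\iota)$ are parametrized by the complement $\Omega^0$ of a discriminant locus in a domain $\Omega$ of type IV (§4.1). Let $\mathcal L$ be the tautological line bundle on $\Omega$. A form of weight $(\mu,4)$ takes values in $\mathcal L^\mu\otimes\lambda(F)^4$. We allow characters, poles and rational multiplicities (Definition 4.1).

**Theorem 1.1 (Theorems 2.2, 3.2, 4.1, 4.2).**

(1) *$\tau(X,\iota)$ does not depend on the Ricci-flat metric.*

(2) *There is an automorphic form $\varDelta$ of weight $(\mu,4)$, without zeros or poles on $\Omega^0$, such that $\tau=\|\varDelta\|$. Here*
$$\mu=\frac12\sum_{p,q}(-1)^{p+q}\bigl(n-(p-q)^2\bigr)\,\mathrm{Tr}\bigl(\iota\,|\,H^{p,q}(X)\bigr).$$
*If $\dim\Omega=2$, then $\Omega$ is a product of two half-planes, and $\mu$ stands for a pair of weights with mean $\mu$.*

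(3) *Suppose that an algebraic one-parameter family $(X_t,\iota)$ has a semistable fiber $\sum E_i$ at $t=0$, in the sense of §3.1. Let $E_i^\circ$ be the set of points lying only on $E_i$, and $X^{(2)}$ the set of points lying on exactly two components. Let $\sum\nu_iE_i$ be the divisor of a relative volume form, normalized by $\min\nu_i=0$. Then*
$$\mathrm{ord}_{t=0}\,\varDelta=\frac12\Bigl\{\chi\bigl((X^{(2)})^\iota\bigr)-\sum_i\nu_i\,\chi\bigl((E_i^\circ)^\iota\bigr)\Bigr\}.$$

Semistable fibers always exist after base change, so (3) determines every multiplicity of $\varDelta$. We prove the invariance, the automorphy and the formula for the order for every finite group acting nontrivially on $H^{2,0}(X)$. In that generality $\Omega$ may be a ball.

For $n=1$, $\tau$ is a constant multiple of $\tau_M^{-4}$ and $\mu=r-6$. Blowing up the node $xy-z^2=t^2$ and applying (3) gives the multiplicity $\frac12(2-0)=1$ of [Yo1].

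In higher dimension new divisors appear. Let $v$ be a primitive invariant Mukai vector of positive rank on $S$, with $v^2=2n-2>0$. Let $X$ be the moduli space of stable sheaves of class $v$ for a generic invariant polarization. Put $\mathcal H_w:=\Omega_M\cap w^\perp$ and

$$\sum_kp_{24}(k)x^k=\prod_{k\ge1}(1-x^k)^{-24},\qquad \sum_na_nx^n=\prod_{k\ge1}\frac{(1+x^k)^{r-22}}{(1-x^k)^{r+2}}\cdot\sum_{k\ge1}\frac{kx^k}{1-x^{2k}}.$$

**Theorem 1.2 (Theorem 5.1).** *For these manifolds, $\varDelta$ has weight $((r-6)a_n,4)$. If $n$ is even, it has no zeros or poles on $\Omega_M\setminus\mathcal D_M$. If $n$ is odd, its divisor there is*
$$\sum_{\{w,\iota w\}}\tfrac12\langle w,\iota w\rangle\,p_{24}(1+w^2/2)\,\mathcal H_w,$$
*where $w$ runs over the vectors of the Mukai lattice with $w+\iota w=v$ and $w^2\ge-2$.*

**Theorem 1.3 (Theorem 6.1).** *Suppose that $S/\iota$ is an Enriques surface and that the components of $v$ in $H^0$ and $H^4$ are even. Put $N=M^\perp$, and let $\gamma\in N^\vee/N$ be the class glued to $v/2$. Then $n$ is odd and $K_F$ is torsion. If $\tau(F)$ denotes the BCOV invariant of $F$, then*
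$$\tau(X,\iota)^3\,\tau(F)^{-6}=C\,\|\Psi_N(\cdot,f_v)\|$$
*for a constant $C>0$. Here $\Psi_N(\cdot,f_v)$ is the Borcherds product, of weight $12a_n$, of the modular form $f_v$ of weight $-4$ with principal part*
$$a_n\,q^{-1}e_0+\sum_{-1\le k<(n-1)/4}\Bigl(\frac{n-1}2-k\Bigr)p_{24}(k+1)\,q^{k-(n-1)/4}\,e_\gamma.\tag{1.2}$$

Every odd $n\ge3$ occurs. For $n=3$, the principal part is $16q^{-1}e_0+(2q^{-3/2}+24q^{-1/2})e_\gamma$ and the weight is $192$.

The combination of determinants in $T$ is due to Bershadsky-Cecotti-Ooguri-Vafa ([B-C-O-V]). Its normalization and its degenerations for trivial $G$ are studied in [F-L-Y], [E-F-M], [E-F], and a version for abelian orbifolds of dimension three is in [Yo4]. Sections 2 and 3 build on these ideas. We do not extend the assertion of [Yo1] on regularized restrictions. In Theorem 1.2, we have not evaluated the multiplicities along $\mathcal D_M$ in closed form.

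The invariant is constructed in §2, its singularity is computed in §3, and its automorphy is proved in §4. Theorems 1.2 and 1.3 are proved in §5 and §6.

## §2. An Invariant of Finite Group Actions

### 2.1 Quillen Metrics

For an equivariant Hermitian bundle $\xi$ on $Y$, the Quillen metric on $\bigotimes_q(\det H^q(Y,\xi)^G)^{(-1)^q}$ is
$$\|\cdot\|_Q^2=\prod_q(\det\square_q^G)^{(-1)^qq}\,\|\cdot\|^2_{L^2}.$$
We normalize $dd^c$ by $c_1=-dd^c\log\|\cdot\|^2$.

**Theorem 2.1 ([B-G-S], [Bi], [Ma]).** *In a smooth projective family, with an invariant Kähler metric on the total space, the Chern form of the Quillen metric is the $(1,1)$-part of the fiber integral*
$$\frac1{|G|}\sum_{h\in G}\int_{Y^h}\mathrm{Td}_h(TY)\,\mathrm{ch}_h(\xi).$$
*When the metrics of $Y$ and $\xi$ are changed, $\log\|\cdot\|_Q^2$ changes by the same average of the integrals of the Bott-Chern classes of $\mathrm{Td}_h\,\mathrm{ch}_h$.*

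We apply this to $\xi=\sum_p(-1)^pp\,\Omega_Y^p$, and denote the resulting line by $\Lambda(Y/G)$. Constant factors that depend only on the conventions for $L^2$-metrics are ignored.

**Lemma 2.1.** *The $L^2$-metric on $\lambda(Y/G)$ does not depend on the Kähler metric. To a frame $\sigma$ of $\Lambda(Y/G)$ corresponds a frame $s$ of $\lambda(Y/G)$, holomorphically in families, such that $\|\sigma\|_Q^2=T(Y/G)\,\|s\|^{-2}$.*

*Proof.* Write $H^{p,q}$ and $H^k$ for the invariant parts. Serre duality gives an isometry
$$\lambda^2\cong\bigotimes_{p>q}\bigl(\det H^{p,q}\otimes(\det H^{q,p})^{-1}\bigr)^{(-1)^{p+q}(q-p)}.$$
A vector $e\otimes\bar e^{-1}$ has norm one for every Kähler metric, which proves the first assertion. From $2p=(p-q)+(p+q)$ we get an isometry $\Lambda^2\cong\lambda^{-2}\otimes\bigotimes_k(\det H^k)^{(-1)^kk}$. The lattice gives a flat frame of $\det H^k$ of norm $V_k$, and the second assertion follows. ∎

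For a root of unity $\zeta$, put $c(\zeta)=|1-\zeta|^{-2}$ if $\zeta\ne1$, and $c(1)=1/12$.

**Lemma 2.2.** *Let $Z$ be a component of $Y^h$, and let $TY|_Z=\bigoplus N_\zeta$ be the eigenbundle decomposition. The part of degree $\dim Z+1$ of the power series $\mathrm{Td}_h(TY)\,\mathrm{ch}_h(\xi)$ is*
$$-c_{\rm top}(TZ)\sum_\zeta c(\zeta)\,c_1(N_\zeta).$$

*Proof.* Let $x_i$ be the Chern roots and $\zeta_i$ the corresponding eigenvalues. Differentiating $\prod(1-y\zeta_i^{-1}e^{-x_i})$ at $y=1$, we find that the series equals $-c_{\rm top}(TZ)\sum_i(\zeta_ie^{x_i}-1)^{-1}$. The coefficient of $x$ in $(\zeta e^x-1)^{-1}$ is $c(\zeta)$. ∎

The group $SL_2(\mathbb Z)$ acts on commuting pairs by $(g,h)\mapsto(g^ah^b,g^ch^d)$.

**Lemma 2.3.** *Let $P$ be an $SL_2(\mathbb Z)$-stable set of commuting pairs in a finite group, and let $\psi$ be a homomorphism from the group to $\mathbb C^*$. Then*
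$$\sum_{(g,h)\in P,\ \psi(g)=1}c(\psi(h))=\frac{|P|}{12}.$$

*Proof.* The orbits of $SL_2(\mathbb Z)$ on pairs of roots of unity are the sets $O_m$ of pairs of exact order $m$. The classical identity $\sum_{\zeta^m=1,\,\zeta\neq1}|1-\zeta|^{-2}=(m^2-1)/12$ shows that the function $\delta_{a,1}c(b)-1/12$ has sum zero on $\bigcup_{d|m}O_d$ for every $m$. By induction, it has sum zero on each $O_m$. The fibers of the equivariant map $(g,h)\mapsto(\psi(g),\psi(h))$ have constant cardinality over each $O_m$, so the assertion follows. ∎

### 2.2 Construction of the Invariant

Let $X$ be a connected compact Kähler manifold with torsion canonical bundle, on which a finite group $G$ acts. By a *volume form* $\Xi$ we mean a root of a nowhere vanishing pluricanonical form. Put $\|\Xi\|^2=\int_X|\Xi\wedge\bar\Xi|$. For a $G$-stable constructible set $W$, put
$$e(W,G):=\frac1{|G|}\sum_{gh=hg}\chi(W^{g,h}).$$

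**Definition 2.1.** For an invariant Ricci-flat Kähler metric, set
$$\tau(X,G):=\mathrm{vol}(X)^{e(X,G)/12}\prod_{[g]}T(X^g/C(g)),\qquad\lambda_G:=\bigotimes_{[g]}\lambda(X^g/C(g)).$$
Here $[g]$ runs over the conjugacy classes and $C(g)$ is the centralizer.

For trivial $G$ this is the BCOV invariant $\tau(X)$, which we extend multiplicatively to disconnected manifolds. Since $2e(W,\langle\iota\rangle)-\chi(W)=3\chi(W^\iota)$, we have
$$\tau(X,\iota)=\tau(X,\langle\iota\rangle)^2/\tau(X).\tag{2.1}$$

Choose frames $\sigma_g$ of $\Lambda(X^g/C(g))$, and let $s$ be the corresponding frame of $\lambda_G$. For an invariant Hermitian metric $\kappa$ on $X$, put
$$Q(\kappa):=\sum_{[g]}\log\|\sigma_g\|^2_{Q,\kappa}-\frac1{12|G|}\sum_{gh=hg}\int_{X^{g,h}}\log|\Xi|_\kappa^2\;c_{\rm top}(X^{g,h},\kappa).\tag{2.2}$$
If $\kappa$ is not Kähler, the Quillen norm is *defined* from that of a Kähler metric by the second part of Theorem 2.1. If $\kappa$ is Ricci-flat and Kähler, then $|\Xi|^2_\kappa=\|\Xi\|^2/\mathrm{vol}(X)$, so
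$$Q(\kappa)=\log\tau(X,G)-\log\|s\|^2-\frac{e(X,G)}{12}\log\|\Xi\|^2.\tag{2.3}$$

**Theorem 2.2.** *$Q(\kappa)$ does not depend on $\kappa$, and $\tau(X,G)$ does not depend on the Ricci-flat metric. In a smooth projective family with holomorphic $s$ and $\Xi$, the function (2.3) is pluriharmonic.*

*Proof.* Theorem 2.1, applied to the first sum in (2.2), gives $|G|^{-1}$ times a sum over commuting pairs. Consider the set $P$ of pairs generating a given abelian subgroup $A$. On $X^A$, decompose $TX=\bigoplus N_\psi$ according to the characters of $A$. Then $TX^g=\bigoplus_{\psi(g)=1}N_\psi$. By Lemmas 2.2 and 2.3, the pairs in $P$ contribute
$$-c_{\rm top}(X^A)\sum_\psi c_1(N_\psi)\sum_{(g,h)\in P,\ \psi(g)=1}c(\psi(h))=-\frac{|P|}{12}\,c_{\rm top}(X^A)\,c_1(TX).$$
This is an identity of invariant polynomials, so it also holds for Bott-Chern classes.

Now $c_1(TX,\kappa)=dd^c\log|\Xi|_\kappa^2$. The product formula for Bott-Chern classes and integration by parts show that the Bott-Chern class of $-c_{\rm top}\,c_1$ is the change of $\log|\Xi|^2\,c_{\rm top}$. Hence the two sums in (2.2) have the same variation in $\kappa$, and in a family they have the same $dd^c$. The assertion on $\tau(X,G)$ follows from (2.3) and Lemma 2.1. ∎

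## §3. Singularity of $\tau$ at a Semistable Fiber

### 3.1 Semistable Models

Let $f:\mathcal X\to B$ be a morphism from a projective manifold onto a compact Riemann surface, and let $G$ act on $\mathcal X$ preserving the fibers. Let $t$ be a coordinate at $0\in B$. We call the fiber $X_0=\sum E_i$ *semistable* if it is a reduced divisor with simple normal crossings, and the stabilizer of each point preserves every $E_i$ through that point.

An algebraic family over a punctured curve acquires such a fiber after base change. Indeed, resolve equivariantly and subdivide the dual complex barycentrically. Then apply the subdivision theorem of [K-K-M-S] to the quotient of this complex by $G$.

We may assume that the other fibers have normal crossings. Let $V$ be the relative logarithmic tangent bundle, $u:V\to T\mathcal X$ the natural map, and $\Sigma=\mathrm{Sing}\,X_0$.

Near a point fixed by an abelian subgroup $A$, there are coordinates in which $A$ is diagonal and $t=x_0\cdots x_k$. Thus a component of $\mathcal X^A$ meeting $X_0$ is of one of two kinds. If $A$ fixes all the $x_i$, it is *horizontal*: its central fiber is semistable and its logarithmic tangent bundle is $V^A$. Otherwise it is *vertical* and lies in $\Sigma$. At $x\in X^{(2)}$, the stabilizer $G_x$ acts on the two normal directions by characters $\psi_x^{\pm1}$.

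**Lemma 3.1.** *Let $W\to B$ be a surjective morphism from a projective manifold of dimension $d+1$, and let $\varphi$ be a smooth closed $(d,d)$-form on $W$. Let $\theta$ be a meromorphic section of a Hermitian line bundle near $W_0$, and let $D$ be the part of its divisor contained in $W_0$. Then*
$$\int_{W_t}\log|\theta|^2\,\varphi=\Bigl(\int_D\varphi\Bigr)\log|t|^2+O(1).$$

*Proof.* By the Poincaré-Lelong formula, $dd^c$ of the left side is $(\int_D\varphi)\delta_0$ plus direct images of smooth forms of top degree. These forms live on $W$ and on resolutions of the horizontal components of $\mathrm{div}(\theta)$. By Weierstrass preparation, the preimage of a disc of radius $\epsilon$ has volume $O(\epsilon^\alpha)$ for some $\alpha>0$, uniformly in its center. Hence the direct images have bounded potentials. ∎

Let $h\in G$. Let $\pi$ be the blow-up of the ideal of $df$ on the horizontal part of $\mathcal X^h$, and let $E$ be its exceptional divisor over $0$. Let $\mathcal X^h_{\rm v}$ be the vertical part over $0$. Define a cycle class on $\Sigma^h$, with complex coefficients, by
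$$\beta_h:=\mathrm{Td}_h(T\mathcal X)\cap\Bigl\{\pi_*\Bigl(\frac{1-\mathrm{Td}(x)^{-1}}x\Big|_{x=-E}\cap[E]\Bigr)-[\mathcal X^h_{\rm v}]\Bigr\}.$$

**Theorem 3.1 ([Yo3, Theorem 4.1]).** *Let $\xi$ be an equivariant Hermitian bundle on $\mathcal X$, and give the fibers the restriction of an invariant Kähler metric of $\mathcal X$. If $\sigma$ is a frame of $\det(Rf_*\xi)^G$ at $0$, then*
$$\log\|\sigma\|_Q^2=\frac1{|G|}\sum_h\Bigl(\int_{\beta_h}\mathrm{ch}_h(\xi)\Bigr)\log|t|^2+O(1).$$

In [Yo3] the fibers are connected. One reduces to this case by a base change unramified at $0$, treating each component with its stabilizer.

### 3.2 Asymptotics of $\tau$

Fix a smooth invariant Hermitian metric $\kappa'$ on $V$, and put $\xi=\sum_p(-1)^pp\,\wedge^pV^\vee$. Integration with respect to the Euler characteristic is denoted by $\int d\chi$.

**Proposition 3.1.** *If $\sigma$ is a frame of $\det(Rf_*\xi)^G$ at $0$, then*
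$$\log\|\sigma\|^2_{Q,\kappa'}=\frac1{|G|}\sum_h\Bigl(\int_{(X^{(2)})^h}c(\psi_x(h))\,d\chi\Bigr)\log|t|^2+O(1).$$

*Proof.* *Step 1.* Apply Theorem 3.1 with a Kähler metric $\kappa$ on $\mathcal X$ and the metric induced by $\kappa'$ on $\xi$. To obtain $\log\|\sigma\|^2_{Q,\kappa'}$, we must add the average over $h$ of
$$\int_{X_t^h}\widetilde{\mathrm{Td}}_h(\kappa,\kappa')\,\mathrm{ch}_h(\xi,\kappa').$$

We use the graph construction of [B-F-M]. Over a horizontal component of $\mathcal X^h$, take the closure in $\mathrm{Gr}(V\oplus T\mathcal X)\times\mathbb P^1$ of the set of pairs $(\text{graph of }\theta u,\ \theta)$ with $\theta\in\mathbb C$. Let $W$ be a resolution of its singularities, and $\mathcal T$ the tautological bundle with the induced metric. Over a smooth fiber, $\mathcal T$ is $(TX_t,\kappa')$ at $\theta=0$ and $(TX_t,\kappa)$ at $\theta=\infty$. Hence $\widetilde{\mathrm{Td}}_h=\pm\int_{\mathbb P^1}\log|\theta|^2\,\mathrm{Td}_h(\mathcal T)$.

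The part $D$ of $\mathrm{div}(\theta)$ in $W_0$ lies over $\Sigma$, since $u$ is injective on $X_0\setminus\Sigma$. Let $\gamma_h$ be the sum of $\beta_h$ and the direct images of the classes $\pm\mathrm{Td}_h(\mathcal T)\cap[D]$. It is an algebraic cycle class on $\Sigma^h$. By Lemma 3.1, the coefficient of $\log|t|^2$ is $|G|^{-1}\sum_h\int_{\gamma_h}\mathrm{ch}_h(\xi)$, and the remainder is bounded.

*Step 2.* Let $Z$ be a component of $E_{ij}^h$, where $E_{ij}=E_i\cap E_j$. The difference of the two residues gives an $h$-equivariant exact sequence
$$0\to\Omega^1_{E_{ij}}(\log)\to V^\vee|_{E_{ij}}\to\mathcal O\to0.$$
Therefore $\xi|_{E_{ij}}=-\sum_p(-1)^p\Omega^p_{E_{ij}}(\log)$ in equivariant $K$-theory.

If $Z$ lies in a third component of $X_0$, the invariant part of $\Omega^1_{E_{ij}}(\log)|_Z$ has rank greater than $\dim Z$, so $\mathrm{ch}_h(\xi)|_Z=0$. Otherwise this invariant part is $\Omega^1_Z(\log)$, and
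$$\mathrm{ch}_h(\xi)|_Z=-d_Z\,c_{\rm top}(T_Z(\log)),\qquad d_Z:=\det(1-h^{-1}|N_{Z/E_{ij}}).$$
This class has top degree on $Z$, so it vanishes on every proper subvariety of $Z$. Every irreducible subvariety of $\Sigma^h$ lies in some $Z$. Thus, if $m_Z$ is the multiplicity of $Z$ in $\gamma_h$, the logarithmic Gauss-Bonnet formula gives
$$\int_{\gamma_h}\mathrm{ch}_h(\xi)=-\sum_Zm_Z\,d_Z\,\chi(Z\cap X^{(2)}).$$

*Step 3.* Let $x\in Z\cap X^{(2)}$. If $\psi_x(h)\ne1$, then $Z$ is a vertical component of $\mathcal X^h$, and the definition of $\beta_h$ gives $-m_Zd_Z=c(\psi_x(h))$.

Suppose that $\psi_x(h)=1$. The number $m_Z$ depends only on the Borel-Moore class of $\gamma_h$ near $x$. There the family is the product of $(\mathbb C^2,\ t=x_0x_1)$, with trivial action, and a representation of $h$. The blow-up and the graph construction respect this product, and the second factor contributes $d_Z^{-1}$ to the Todd classes. Hence $-m_Zd_Z$ is an absolute constant $c_0$.

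To find $c_0$, take $G=\{1\}$ and an elliptic surface with a fiber of type $I_k$, $k\ge2$. The nearby fibers are $\mathbb C^*/q^{\mathbb Z}$ with $q=t^k$. The flat metric $|dz/z|^2$ is a smooth metric on $V$, so we may use it as $\kappa'$. By Kronecker's limit formula, the determinant of the Laplacian is comparable to $|q|^{1/6}$ times a power of $\log|q|^{-1}$. The $L^2$-norms are powers of $\log|q|^{-1}$ as well. Thus $kc_0=k/12$, and $c_0=c(1)$. ∎

**Theorem 3.2.** *Suppose that the smooth fibers are as in §2.2. Let $\Xi$ be a relative volume form with divisor $\sum\nu_iE_i$, where $\min\nu_i=0$. Let $X^{(1)}_\nu$ be the union of the $E_i^\circ$ with $\nu_i=\nu$. Then*
$$\log\tau(X_t,G)=\frac1{12}\Bigl\{e(X^{(2)},G)-\sum_\nu\nu\,e(X_\nu^{(1)},G)\Bigr\}\log|t|^2+O(\log\log|t|^{-1}).$$
*If $e(X_t,G)=0$, the condition $\min\nu_i=0$ is unnecessary.*

*Proof.* We evaluate $Q(\kappa')$. Choose $\sigma_g$ as in Proposition 3.1, for the horizontal part of $\mathcal X^g$ and the group $C(g)$. A point $x\in(X^{(2)})^g$ lies on this part exactly when $\psi_x(g)=1$. By Lemma 2.3, applied to the commuting pairs of $G_x$, the first sum in (2.2) is $\frac1{12}e(X^{(2)},G)\log|t|^2+O(1)$.

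By Lemma 3.1 and the logarithmic Gauss-Bonnet formula, the integral over $X_t^{g,h}$ in (2.2) is $\sum_i\nu_i\chi((E_i^\circ)^{g,h})\log|t|^2+O(1)$.

It remains to estimate the last two terms of (2.3). By [St], the direct images of the sheaves of logarithmic forms are the graded pieces of Deligne's canonical extension. Since the monodromy is unipotent, the flat frames used in Lemma 2.1 generate its determinant. So $s$ is a frame of the canonical extension of $\lambda_G$, and $\log\|s\|=O(\log\log|t|^{-1})$ by [Sc]. Finally, integration in the coordinates $x_i$ shows that $\|\Xi\|^2$ lies between a positive constant and a power of $\log|t|^{-1}$, because $\min\nu_i=0$. ∎

## §4. Automorphy of $\tau$

### 4.1 The Period Domain

Let $X$ be hyperkähler, and let $G$ act on $H^{2,0}(X)$ by a nontrivial character $\chi_0$. Then $X$ is projective. Fix an invariant ample class $\ell$ in $L=H^2(X,\mathbb Z)$. Let $\Omega$ be the connected component, containing the period of $X$, of
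$$\{[z]\in\mathbb P(L_{\mathbb C});\ gz=\chi_0(g)z\ \ (g\in G),\ \langle z,z\rangle=0,\ \langle z,\bar z\rangle>0\}.$$
It is a domain of type IV if $\chi_0^2=1$, and a ball otherwise.

Let $\mathfrak M$ be the component of the marked moduli space containing $X$. By the Torelli theorem of Verbitsky and Markman ([Mk1]), the points of $\mathfrak M$ at which $\ell$ is ample are determined by their periods. Moreover, the period map identifies the polarized moduli space with a Zariski open subset of an arithmetic quotient. Let $\Omega^0\subset\Omega$ be the set of periods of such points, and put $\mathcal D=\Omega\setminus\Omega^0$.

**Lemma 4.1.** *The pair $(X,G)$ extends to a family over $\Omega^0$. There is a group $\Gamma$ of automorphisms of this family which acts on $\Omega$ as an arithmetic group, and $\mathcal D/\Gamma$ is algebraic. Over an algebraic curve in $\Omega^0/\Gamma$, the family becomes algebraic after deleting finitely many points and passing to a finite cover.*

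*Proof.* By [Mk2, Theorem 1.1, Lemma 2.1], $\mathfrak M$ carries a universal family, and every local system on $\mathfrak M$ is trivial. For a monodromy operator $\gamma\in O(L)$, the isomorphisms between the fibers over $p$ and $\gamma p$ that realize the change of marking form a local system of finite sets. Hence $\gamma$ has finitely many lifts to the universal family, and a lift may be prescribed on one fiber. So the action of $G$ extends to the universal family. It preserves the fibers over $\Omega^0$ by the Torelli theorem.

Let $\Gamma$ be the group of lifts which fix $\ell$, preserve $\Omega$ and commute with $G$. Its image has finite index in the centralizer of $G$ in the stabilizer of $\ell$ in $O(L)$, so it is arithmetic. By Borel's theorem, the map from $\Omega/\Gamma$ to the polarized period space is algebraic. Hence $\mathcal D/\Gamma$ is algebraic, and a finite cover of an open part of any curve carries an algebraic family of polarized manifolds. After shrinking and taking a further cover, their finite automorphism groups form a constant group scheme. The action of $G$ is then algebraic. ∎

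### 4.2 Construction of the Automorphic Form

Let $\mathcal A$ be a tensor product of rational powers of determinants of Hodge bundles on $\Omega^0$, with its $L^2$-metric. Along a divisor, its *canonical extension* is defined on a local cover on which the monodromy is unipotent.

**Definition 4.1.** An *automorphic form* with values in $\mathcal A$ is a multivalued holomorphic section $\varDelta$ on $\Omega^0$ with the following properties.

(a) Some power of $\varDelta$ is single valued, and is $\Gamma$-invariant up to a unitary character.

(b) At a general point of each divisor $\{t=0\}$ in $\mathcal D$, $\varDelta$ is $t^a$ times a frame of the canonical extension, with $a\in\mathbb Q$.

(c) At each puncture of an algebraic curve in $\Omega^0/\Gamma$, we have $\log\|\varDelta\|=a\log|t|+O(\log\log|t|^{-1})$ with $a\in\mathbb Q$.

We call $a$ the *order* of $\varDelta$.

**Theorem 4.1.** *There is an automorphic form $\varDelta_G$ with values in $\mathcal L^{n\,e(X,G)/12}\otimes\lambda_G$, nowhere zero on $\Omega^0$, such that $\tau(X,G)=\|\varDelta_G\|^2$.*

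*Proof.* By Fujiki's relation, $H^{2n,0}=\mathcal L^n$ isometrically up to a constant. By Theorem 2.2, $\tau(X,G)$ is locally the squared norm of a holomorphic frame, unique up to a constant of modulus one. Analytic continuation gives a multivalued section $\varDelta_G$. Property (c) follows from Lemma 4.1 and Theorem 3.2.

At a general point of a divisor in $\mathcal D$, choose coordinates $(t,y)$ that are algebraic on a torsion free arithmetic quotient, with the divisor given by $t=0$. Pass to a root of $t$ so that the monodromy is unipotent, and let $e$ be a frame of the canonical extension. The function $\log|\varDelta_G/e|$ is pluriharmonic for $t\ne0$. Hence it equals $a\log|t|+\mathrm{Re}\,\phi(t,y)$, with $a\in\mathbb R$ and $\phi$ holomorphic for $t\ne0$.

Each disc $y=\text{const}$ is part of an algebraic curve. By (c), $\phi(\cdot,y)$ has no polar part, and $a$ is rational. This proves (b).

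Since $\Omega$ is simply connected, $\pi_1(\Omega^0)$ is generated by loops around the divisors in $\mathcal D$. These divisors form finitely many $\Gamma$-orbits, so some power $\varDelta_G^k$ is single valued. For $\gamma\in\Gamma$, the holomorphic function $\gamma^*\varDelta_G^k/\varDelta_G^k$ has modulus one and is therefore constant. This proves (a). ∎

**Theorem 4.2.** *Assertions (2) and (3) of Theorem 1.1 hold.*

*Proof.* The preceding proof also applies to the same family with the trivial group. By (2.1), $\tau(X,\iota)=\|\varDelta\|$, where $\varDelta=\varDelta_{\langle\iota\rangle}^4/\varDelta_{\{1\}}^2$. Theorem 3.2 gives (3). The form $\varDelta$ takes values in $\mathcal L^{n\chi(F)/2}\otimes\mathcal B\otimes\lambda(F)^4$, where
$$\mathcal B=\bigotimes_{p,q}\bigl(\det H^{p,q}_+\otimes(\det H_-^{p,q})^{-1}\bigr)^{(-1)^{p+q}(q-p)}$$
and $H^{p,q}_\pm$ are the eigenspaces of $\iota$ in $H^{p,q}(X)$.

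Let $N\subset L$ be the anti-invariant lattice. By [L-L], $\mathfrak{so}(L_{\mathbb C})$ acts on each $H^k(X,\mathbb C)$, compatibly with parallel transport and automorphisms. The element $J_z$ which is $2$ on $z$, $-2$ on $\bar z$ and $0$ on their orthogonal complement acts on $H^{p,q}$ by $p-q$. The subalgebra $\mathfrak{so}(N_{\mathbb C})$ contains $J_z$, commutes with $\iota$ and preserves the polarization.

Thus $\mathcal B$ is a homogeneous Hermitian line bundle on all of $\Omega$. It is given by the character
$$x\mapsto-\sum_k(-1)^k\,\mathrm{Tr}(\iota J_zx\,|\,H^k)$$
of the isotropy algebra $\mathfrak{so}(2)\oplus\mathfrak{so}(b)$, where $b=\dim\Omega$. If $b\ne2$, the character vanishes on $\mathfrak{so}(b)$. As $J_z$ acts on $\mathcal L$ by $2$, we get $\mathcal B=\mathcal L^{\mu'}$ up to a unitary character of $\Gamma$, where
$$\mu'=-\tfrac12\sum(-1)^{p+q}(p-q)^2\,\mathrm{Tr}(\iota\,|\,H^{p,q}).$$
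If $b=2$, the same computation gives the mean of the two weights. Finally, the Lefschetz formula for $\chi(F)$ shows that $\mu'+n\chi(F)/2=\mu$. ∎

## §5. The Divisor of $\varDelta$ for Moduli Spaces of Sheaves

Let $N=M^\perp$ in the $K3$ lattice, and fix one component of $\Omega_M$. Let $\Gamma^0$ be the group of isometries of $N$ which preserve this component and act trivially on $N^\vee/N$. Write $v=(\rho,c,s)$, with $\rho>0$ and $c\in M$.

We call $H\in M$ with $H^2>0$ *generic* if it is not orthogonal to any nonzero $x\in M$ with $x^2\ge-\max\{8,\rho^2(v^2+2\rho^2)\}$. Fix such an $H$. If $z\notin\mathcal D_M$, no root $d$ is orthogonal to both $H$ and $z$. Indeed, $(d+\iota d)^2\ge-8$ would force $d\in N$. Hence $z$ is the period of a $K3$ surface $S_z$ with involution on which $H$ is ample.

Let $M_H(w)$ be the moduli space of $H$-semistable sheaves of class $w$, and put $X_z=M_H(v)$ on $S_z$. We use the following fact ([Ys], [B-M]). Suppose that $w$ is algebraic and primitive, has positive rank, satisfies $w^2\ge-2$, and that semistability implies stability. Then $M_H(w)$ is a deformation of the Hilbert scheme of $1+w^2/2$ points, so its Euler characteristic is $p_{24}(1+w^2/2)$. If $w^2>0$, its second cohomology is $w^\perp$.

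Put $R=\{w;\ w+\iota w=v,\ w^2\ge-2\}$. The hyperplanes $\mathcal H_w$, $w\in R$, are locally finite, because $(w-\iota w)^2=4w^2-v^2$ is bounded below.

**Lemma 5.1.** *The polystable sheaves of class $v$ on $S_z$ which are not stable are the sums $W\oplus W'$ of stable sheaves of classes $w$ and $\iota w$, where $w\in R$ and $z\in\mathcal H_w$. For such $w$, every semistable sheaf of class $w$ is stable, and $\langle w,\iota w\rangle\ge2$.*

*Proof.* Let $W$ be a proper stable summand of class $w$, and put $x=\rho\,c_1(W)-\mathrm{rk}(W)\,c$. By [H-L, Theorem 4.C.3], $x\cdot H=0$ and $4x^2\ge-\rho^2(v^2+2\rho^2)$. By the Hodge index theorem, $(x+\iota x)^2\ge4x^2$. As $H$ is generic, $x+\iota x=0$.

Comparing reduced Hilbert polynomials, we get $w+\iota w=kv$ with $k=2\,\mathrm{rk}(W)/\rho<2$. Since $v$ is primitive, $k=1$. This gives the description of the summands. If $W$ is any semistable sheaf of class $w$, this description applied to the stable factors of $W\oplus\iota^*W$ shows that $W$ is stable.

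Since $z\notin\mathcal D_M$, we have $(w-\iota w)^2\le-4$. Thus $4\langle w,\iota w\rangle=v^2-(w-\iota w)^2\ge6$. ∎

Away from $\mathcal D_M$ and the $\mathcal H_w$, the manifold $X_z$ is hyperkähler, $\iota$ acts on it anti-symplectically, and its period is $z$. The family is $\Gamma^0$-equivariant and is algebraic over a torsion free arithmetic quotient. So §4.2 applies to it.

In such a quotient, take an algebraic curve $B$ crossing one of the hyperplanes transversally at a general point $t=0$ outside $\mathcal D_M$. Let $\overline{\mathcal X}\to B$ be the relative moduli space, and $Z$ its strictly semistable locus over $0$. Its points are those of $\bigsqcup M_H(w)\times M_H(\iota w)$, where $\{w,\iota w\}$ runs over the pairs defining this hyperplane. The stable locus is smooth over $B$, and Mukai's symplectic form gives a relative volume form without zeros on it.

**Lemma 5.2.** *The blow-up of $\overline{\mathcal X}$ along $Z$ has a semistable fiber at $0$. Over $W\oplus W'$, the exceptional fiber is*
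$$\mathbb P\,\mathrm{Ext}^1(W,W')\times\mathbb P\,\mathrm{Ext}^1(W',W)=\mathbb P^m\times\mathbb P^m,\qquad m=\langle w,\iota w\rangle-1.$$
*The double locus in it is the zero locus of the Serre pairing. The exceptional divisor has $\nu=m$, and the proper transform of the central fiber has $\nu=0$.*

*Proof.* Put $E=W\oplus W'$. By Luna's slice theorem, the germ of $\overline{\mathcal X}$ at $E$ is the quotient by $\mathbb C^*=\mathrm{Aut}(E)/\text{scalars}$ of the versal deformation space of $E$ over $B$ (cf. [K-L-S]). Write an element of $\mathrm{Ext}^1(E,E)$ as $(u,x,y)$, where $u$ is the diagonal part. The weights of $\mathbb C^*$ on $u,x,y$ are $0,1,-1$.

Since $\det E$ extends, the obstructions lie in the traceless part of $\mathrm{Ext}^2(E,E)$, which is a line. So the versal space is defined by one invariant equation in $(u,x,y,t)$. At $t=0$, its quadratic part is the Yoneda square, that is, the Serre pairing $\langle x,y\rangle$. The coefficient of $t$ is the first order obstruction to extending $W$. The trace of this obstruction is the product of $c_1(W)$ with the Kodaira-Spencer class ([H-T]), which is nonzero by transversality.

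We can therefore solve the equation for $t$. The solution vanishes on $x=y=0$, because $W$ does not deform off the central fiber. Hence
$$t=\sum a_{ij}x_iy_j,$$
where the $a_{ij}$ are invariant functions and $(a_{ij}(0))$ is a nonzero multiple of the Serre pairing.

Thus $\overline{\mathcal X}$ is locally the product of the $u$-space and the cone over the Segre variety $\mathbb P^m\times\mathbb P^m$. Its blow-up is smooth, and $t$ vanishes simply on the exceptional divisor. The proper transform of the central fiber meets this divisor transversally along $\langle x,y\rangle=0$. The normal bundle of the Segre variety is $\mathcal O(-1,-1)$, so adjunction gives $\nu=m$. ∎

**Theorem 5.1.** *Theorem 1.2 holds.*

*Proof.* The fixed points of $\iota$ in $M_H(w)\times M_H(\iota w)$ are the sheaves $E=W\oplus\iota^*W$. They form a copy of $M_H(w)$.

Such an $E$ is naturally equivariant. The induced involution of $\mathrm{Ext}^1(E,E)$ exchanges the $x$-space and the $y$-space by an isomorphism $\phi$, and changes the sign of the symplectic form. Its fixed space is therefore isotropic, which means that $\langle x,\phi x'\rangle$ is symmetric. So the fixed locus in the exceptional fiber is a $\mathbb P^m$, and it meets the double locus in a smooth quadric $Q$.

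By Theorem 1.1 (3) and Lemma 5.2, the pair $\{w,\iota w\}$ contributes
$$\tfrac12\bigl\{\chi(Q)-m\,(m+1-\chi(Q))\bigr\}\,p_{24}(1+w^2/2)$$
to the order. If $m$ is odd, then $\chi(Q)=m+1$ and the bracket equals $m+1$. If $m$ is even, then $\chi(Q)=m$ and the bracket vanishes. Since $m+1=n-1-w^2$, we have $m\equiv n\pmod2$. This gives the divisor.

For the weight, we use Markman's theorem ([Mk3], and [Ob] for complex coefficients). An isometry of the complexified Mukai lattice taking $v$ to $v'$ induces a unique graded isomorphism of the cohomology rings of the moduli spaces compatible with the normalized universal classes. This correspondence respects composition. Take $v'=(1,0,1-n)$ and an isometry which is the identity on $N$. The induced isomorphism commutes with $\iota$ and preserves the Hodge types. By the description of the cohomology of Hilbert schemes ([G-S]), the sum $\sum_{p,q}\mathrm{Tr}(\iota|H^{p,q}(X))\,y^{p-q}$ is the coefficient of $x^n$ in
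$$\prod_{k\ge1}(1-x^k)^{-r-2}(1+x^k)^{r-20}(1+y^2x^k)^{-1}(1+y^{-2}x^k)^{-1}.$$
There is no odd cohomology. Applying $\frac12(x\partial_x-(y\partial_y)^2)$ and putting $y=1$, we get $\mu=(r-6)a_n$. ∎

## §6. Borcherds Products Arising from Enriques Surfaces

Let $M=\mathrm{II}_{1,9}(2)$, so that $N=\mathrm{II}_{1,1}\oplus\mathrm{II}_{1,9}(2)$. Suppose that $\rho$ and $s$ are even. Then $v^2\equiv0\pmod4$, so $n$ is odd. Put $j=(n-1)/4$.

The solutions of $w+\iota w=v$ are the vectors $w=v/2+l$ with $l\in\gamma+N$, and $\gamma\neq0$ since $v$ is primitive. If $w^2=2k$, then $l^2/2=k-j$, and the multiplicity in Theorem 1.2 is
$$b_k:=(2j-k)\,p_{24}(k+1).$$

### 6.1 The Fixed Locus

**Lemma 6.1.** *Every component of $F$ has torsion canonical bundle and Euler characteristic zero. For the family over $B$ in §5,*
$$\log\tau(F_t)=\frac13\sum_{\{w,\iota w\}}b_{w^2/2}\,\log|t|+O(\log\log|t|^{-1}).$$

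*Proof.* Shrink $B$ so that $H^{2,0}(S_t)$ is a trivial bundle. Let $\mathcal F$ be the fixed locus in the stable locus of $\overline{\mathcal X}$, with relative tangent bundle $\mathcal T$ and normal bundle $\mathcal N$. Since $\iota$ is anti-symplectic, $\mathcal N\cong\mathcal T^\vee$.

For a twisted universal sheaf $\mathcal E$ over $\mathcal F$, the complex $R\mathcal Hom(\mathcal E,\mathcal E)$ is untwisted and equivariant. It descends to the family of Enriques surfaces. The invariant and anti-invariant parts of its direct image on $\mathcal F$ are $\mathcal O-\mathcal T$ and $\mathcal O-\mathcal N$. They are the direct images of the descended complex and of its twist by a torsion line bundle.

By the Grothendieck-Riemann-Roch theorem, $\mathrm{ch}(\mathcal T)=\mathrm{ch}(\mathcal T^\vee)$ in the rational Chow ring of $\mathcal F$. So the odd Chern classes of $\mathcal T$ are torsion. As $n$ is odd, the first assertion follows. We also obtain a relative volume form without zeros on $\mathcal F$.

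The fixed locus in the blow-up of Lemma 5.2 is a semistable model of $F_t$. Its non-exceptional components have $\nu=0$. Its exceptional components contribute nothing to $\sum\nu_i\chi(E_i^\circ)$, because $\chi(\mathbb P^m\setminus Q)=0$ for odd $m$. Its double locus has Euler characteristic $2\sum b_{w^2/2}$. Now apply Theorem 3.2. ∎

### 6.2 The Modular Form $f_v$

Let $\rho_N$ be the Weil representation on the space with basis $e_\beta$, $\beta\in N^\vee/N$. It is real and factors through $SL_2(\mathbb Z/2)$. Write $q=e^{2\pi iu}$ and $D=q\,d/dq$, and let $[q^a]$ denote a Fourier coefficient. Since $\eta^{-24}=\sum p_{24}(k+1)q^k$ and $D\eta^{24}=E_2\,\eta^{24}$, every power series $\phi$ in $q^{1/2}$ without constant term satisfies
$$\sum_{-1\le k<j}b_k\,[q^{j-k}]\phi=[q^j]\,\frac{2D\phi-E_2\phi}{\eta^{24}}.\tag{6.1}$$

**Lemma 6.2.** *There is a unique modular form $f_v$ of weight $-4$ and type $\rho_N$, holomorphic on the upper half-plane, with principal part (1.2). The constant term of its $e_0$-component is $24a_n$.*

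*Proof.* By [Bo2, Theorem 3.1], $f_v$ exists if (1.2) pairs to zero with all cusp forms of weight $6$ and type $\rho_N$. Each component of such a form lies in $S_6(\Gamma(2))=\mathbb C\,\eta^{12}$. We have $[q^1]\eta^{12}=0$, and (6.1) vanishes for $\phi=\eta^{12}$. So $f_v$ exists. It is unique because its weight is negative.

Put
$$g=\frac{64E_6(2u)-E_6(u)}{63}=1+8q+\cdots,\qquad\phi=\frac{E_6(u)-E_6(u/2)}{504}=q^{1/2}+32q+\cdots.$$
Then $g$ has weight $6$ for $\Gamma_0(2)$, and $u^{-6}g(-1/u)=-8\phi$. Since $|N^\vee/N|=2^{10}$, inducing $g\,e_0$ to $SL_2(\mathbb Z)$ gives the form
$$g\,e_0-\tfrac12\sum_\beta\phi_\beta\,e_\beta,$$
where $\phi_\beta$ is the part of $\phi$ with exponents in $\beta^2/2+\mathbb Z$. Its pairing with $f_v$ has weight $2$ and level one, so it has no constant term. By (6.1), the required constant term is therefore
$$8a_n+\tfrac12[q^j]\,(2D\phi-E_2\phi)\,\eta^{-24}.\tag{6.2}$$

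The Serre derivative $2D\phi-E_2\phi=32q+\cdots$ is a holomorphic form of weight $8$ for $\Gamma^0(2)$. It vanishes at $\infty$ to the largest order allowed by the valence formula, so it equals $32\,\eta(u)^{32}\eta(u/2)^{-16}$.

On the other hand, Legendre's identity reads
$$\sum_{m\ \rm odd}\sigma_1(m)x^m=x\prod_k(1-x^{4k})^8(1-x^{2k})^{-4}.$$
Putting $r=10$ and $x=q^{1/4}$ in the definition of $a_n$, we get $a_n=[q^j]\,\eta(u)^8\eta(u/2)^{-16}$ for odd $n$. Thus (6.2) equals $8a_n+16a_n$. ∎

**Theorem 6.1.** *Theorem 1.3 holds.*

*Proof.* By [Bo1, Theorem 13.3] and Lemma 6.2, $\Psi=\Psi_N(\cdot,f_v)$ has weight $12a_n$ and divisor
$$a_n\mathcal D_M+\sum_{\{w,\iota w\}}b_{w^2/2}\,\mathcal H_w,$$
and $\|\Psi\|$ is $\Gamma^0$-invariant. Consider
$$U:=3\log\tau(X,\iota)-6\log\tau(F)-\log\|\Psi\|.$$

By Theorem 5.1, $\tau(X,\iota)$ is the norm of a form of weight $(4a_n,4)$. By Lemma 6.1 and the proof of Theorem 4.1, $\tau(F)$ is the squared norm of an automorphic form with values in $\lambda(F)$. Hence $U$ is the logarithm of the absolute value of an automorphic form of weight $(0,0)$. At a hyperplane $\mathcal H_w$, each pair contributes $3b_{w^2/2}-2b_{w^2/2}-b_{w^2/2}=0$ to its order. So $U$ is pluriharmonic on $\Omega_M\setminus\mathcal D_M$, with logarithmic singularities along $\mathcal D_M$.

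The group $O(N)$ is transitive on the roots of $N$ ([Na]). A root in the summand $\mathrm{II}_{1,1}$ is fixed by $O(\mathrm{II}_{1,9}(2))$. This group surjects onto the orthogonal group of the discriminant form ([Ni]). Its element $-1$ acts trivially on $N^\vee/N$ and exchanges the two components of the period domain. Thus $\Gamma^0$ is also transitive on the roots, and $U$ has the same coefficient along every component of $\mathcal D_M$.

Consequently one of $\pm U$ is plurisubharmonic on $\Omega_M/\Gamma^0$. The boundary of the normal projective Baily-Borel compactification has codimension at least two. So this function extends across the boundary, and it is constant by the maximum principle. ∎
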